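\documentclass[11pt,twoside,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newcommand{\rr}{\mathbb R}
\newcommand{\rn}{{\mathbb R^n}}
\newcommand{\zz}{\mathbb Z}
\newcommand{\nn}{\mathbb N}
\newcommand{\cx}{\mathcal X}
\newcommand{\cy}{\mathcal Y}
\newcommand{\cw}{\mathcal W}
\newcommand{\cv}{\mathcal V}
\newcommand{\cs}{\mathcal S}
\newcommand{\df}{\dot F^s_{p,q}}
\newcommand{\db}{\dot B^s_{p,q}}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{\bf Triebel-Lizorkin Spaces and Uniform Rectifiability of Metric Spaces}
\author{Claude}
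\date{Autonomous unpublished manuscript}
\maketitle
{\renewcommand{\thefootnote}{}
\footnotetext{2020 {\it Mathematics Subject Classification}. Primary 46E35; Secondary 28A75, 30L99, 42B35.}
\footnotetext{{\it Key words and phrases}. Ahlfors regular space, Besov space, Triebel-Lizorkin space, change of variables, uniform rectifiability, monotone transport.}}

\begin{center}
\begin{minipage}{12cm}\small
{\bf Abstract}\quad Let $\cx$ be a complete unbounded Ahlfors $n$-regular metric space, and let $1<p<\infty$, $1<q\le\infty$ and $0<s<1/p$. This paper determines when a measurable change of variables identifies the Triebel-Lizorkin space $\df(\cx)$ with the classical space $\df(\rn)$. If $s<1/q$, such a change of variables always exists. If $s\ge1/q$, it exists if and only if $\cx$ is uniformly rectifiable in the sense of David and Semmes. For Besov spaces it exists for all $\cx$ and all $q$. In each case it can be chosen to preserve the measure. The restriction $s<1/p$ in the characterization of uniform rectifiability is sharp.
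\end{minipage}
\end{center}

\section{Introduction}\label{s1}

Besov and Triebel-Lizorkin spaces have been constructed on large classes of metric measure spaces, where they share most of the formal properties of their Euclidean models; see \cite{hmy,my,yz,kyz,gkz}. This raises a basic question: when are they simply the Euclidean spaces written in other coordinates? We answer this question for Ahlfors regular spaces and smoothness $s<1/p$. The answer gives a new characterization of uniform rectifiability.

We begin with the geometric notions, which come from \cite{ds91,ds93,bhs}. Here and below, $n\in\nn$, and $B(x,r)$ is the open ball with center $x$ and radius $r$.

\begin{defn}\label{d1.1}
(i) An \emph{$n$-regular space} is a complete metric space $(\cx,d)$ with a Borel regular measure $\mu$ such that, for some $C_0\ge1$,
$$C_0^{-1}r^n\le\mu(B(x,r))\le C_0r^n\quad\text{for all }x\in\cx\text{ and }r\in(0,\infty).$$

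(ii) Such a space is \emph{uniformly rectifiable} if there exist $c,C>0$ such that every ball $B(x,r)$ contains a set of measure at least $cr^n$ which is the image of a subset of $B(0,r)\subset\rn$ under a $C$-Lipschitz map.
\end{defn}

An $n$-regular space is unbounded, and is an RD-space in the sense of \cite{hmy,yz}. It is convenient to describe its function spaces by differences. We write $m_S(f)$ for the mean of $f$ on $S$, and we always assume that
$$0<s<1,\qquad 1<p<\infty,\qquad 1<q\le\infty.$$

\begin{defn}\label{d1.2}
For a measurable function $f$ on $\cx$ and $j\in\zz$, let
$$\Delta_jf(x)\equiv m_{B(x,2^{-j})}(|f-f(x)|).$$
The spaces $\db(\cx)$ and $\df(\cx)$ are defined by the finiteness of
$$\|f\|_{\db}\equiv\|\{2^{js}\Delta_jf\}_{j\in\zz}\|_{\ell^q(L^p)}
\quad\text{and}\quad
\|f\|_{\df}\equiv\|\{2^{js}\Delta_jf\}_{j\in\zz}\|_{L^p(\ell^q)},$$
respectively.
\end{defn}

Modulo constants, these are the spaces of Han, M\"uller and Yang \cite{hmy}, and on $\rn$ they are the classical ones; see \cite{my,kyz,gkz}.

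\begin{defn}\label{d1.3}
Let $\cx$ and $\cy$ be metric measure spaces. A \emph{change of variables} $\Phi:\cx\to\cy$ is a Borel isomorphism between Borel subsets of full measure such that $\Phi$ and $\Phi^{-1}$ map null sets to null sets. It \emph{preserves} $\df$ if $\|f\circ\Phi\|_{\df(\cx)}$ and $\|f\|_{\df(\cy)}$ are comparable, uniformly over all measurable $f$. The same term is used for $\db$.
\end{defn}

No continuity is required of $\Phi$. Our main result is the following.

\begin{thm}\label{t1.1}
Let $\cx$ be an $n$-regular space and $1/q\le s<1/p$. Then the three conditions below are equivalent.

{\rm(i)} $\cx$ is uniformly rectifiable.

{\rm(ii)} Some change of variables $\Phi:\cx\to\rn$ preserves $\df$.

{\rm(iii)} For every $\theta\in(0,1)$, there exists a measure-preserving change of variables $\Phi:\cx\to\rn$ which preserves $\dot F^{s_1}_{p_1,q_1}$ and $\dot B^{s_1}_{p_1,q_1}$ for all $p_1\in(1,\infty)$, $q_1\in(1,\infty]$ and $s_1\in(0,\theta/p_1)$.
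\end{thm}

Clearly (iii) implies (ii). That (i) implies (iii) is proved in Section \ref{s4}, and that (ii) implies (i) in Section \ref{s5}. Neither end of the range $1/q\le s<1/p$ can be moved.

\begin{thm}\label{t1.2}
{\rm(i)} Let $\cx$ and $\cy$ be arbitrary $n$-regular spaces and $\theta\in(0,1)$. There exists a measure-preserving change of variables $\Phi:\cx\to\cy$ which preserves $\db$ whenever $s<\theta/p$, and $\df$ whenever $s<\theta\min\{1/p,1/q\}$.

{\rm(ii)} There exists a uniformly rectifiable $n$-regular space $\cx$ such that, if $s\ge1/p$, no change of variables $\Phi:\cx\to\rn$ preserves $\df$.
\end{thm}

These theorems also give information about Euclidean spaces.

\begin{cor}\label{c1.1}
Let $m<n$ be positive integers and $s<1/p$. A change of variables $\Phi:\rr^m\to\rn$ for which $\|f\circ\Phi\|_{\dot F^{sm/n}_{p,q}(\rr^m)}$ and $\|f\|_{\df(\rn)}$ are uniformly comparable exists if and only if $s<1/q$.
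\end{cor}

Theorem \ref{t1.2}(i) is proved in Section \ref{s3}, and Theorem \ref{t1.2}(ii) and Corollary \ref{c1.1} in Section \ref{s6}.

\begin{rem}\label{r1.1}
(i) Theorem \ref{t1.1} covers the fractional Sobolev spaces $\dot F^s_{p,2}$ for $1/2\le s<1/p$, and the Haj\l asz spaces $\dot M^{s,p}=\dot F^s_{p,\infty}$ for all $0<s<1/p$.

(ii) The inhomogeneous norms are equivalent to the sum of the $L^p$ norm and the homogeneous norm; see Yang and Zhou \cite[Theorem 1.2 and Remark 1.1]{yz}. Hence the maps in Theorems \ref{t1.1}(iii) and \ref{t1.2}(i) also preserve the corresponding inhomogeneous spaces.

(iii) The map constructed for Theorem \ref{t1.1}(iii) is bi-Lipschitz, with one constant, on each of countably many disjoint compact sets which cover almost all of $\cx$. No connectedness of $\cx$ and no Poincar\'e inequality is assumed.
\end{rem}

We now describe the closest earlier work. Changes of variables which preserve function spaces have mostly been studied in situations where they are forced to be bi-Lipschitz or quasiconformal. For first order Sobolev spaces this goes back to Vodop'yanov and Gol'dshtein; see \cite{ve}. For homeomorphisms and fractional smoothness, see \cite{bs,kyz}. The bound $s<\min\{1/p,1/q\}$ is familiar from the Haar system, which for $1<q<\infty$ and $s>0$ is an unconditional basis of $F^s_{p,q}(\rr)$ exactly in this range; the sufficiency is due to Triebel \cite{tr} and the necessity to Seeger and Ullrich \cite{su}. Theorem \ref{t1.2}(i), the easier part of this paper, is a metric counterpart of the sufficiency. It is also close in spirit to Milne's use of Peano curves \cite{mi}.

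Uniformly rectifiable metric spaces were characterized by flatness and by corona decompositions in Bate, Hyde and Schul \cite{bhs}. Square function descriptions of $L^p$ and of first order Sobolev spaces on uniformly rectifiable subsets of Euclidean spaces were given in \cite{ad,amv}, and Tolsa \cite{to} characterized such sets by transport distances to flat measures. To our knowledge, neither implication between (i) and (ii) of Theorem \ref{t1.1} was known, even for subsets of the plane.

The main difficulty in constructing $\Phi$ is that bi-Lipschitz pieces distort the measure, and this distortion accumulates when the holes between the pieces are filled repeatedly. In general it cannot be corrected by a bi-Lipschitz map \cite{bk}. We correct it by a monotone transport plan, which matches the masses exactly and is bi-Lipschitz at a fixed proportion of points. For the converse, we show that a jump of $\Phi^{-1}$ has a logarithmically divergent cost when $sq\ge1$, so that jumps occur only on a Carleson family of cubes. The count of jumps is related to the inequality of Bourgain and Nguyen \cite{bn}. The final passage to Lipschitz images follows the pattern of the arguments of Jones \cite{j} and of David and Semmes \cite{ds91}.

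We close with notation. The letters $C$ and $c$ stand for positive constants which depend only on the fixed data and may change at each occurrence. We write $a\ls b$ for $a\le Cb$, and $a\sim b$ for $a\ls b\ls a$. All metrics are denoted by $d$, the measure on $\cy$ by $\nu$, and Lebesgue measure by $|\cdot|$. For a measurable set $S$ in an $n$-regular space, $\ell(S)$ is the $n$-th root of its measure and $\chi_S$ is its characteristic function. The Hardy-Littlewood maximal operator is denoted by $M$. We often use the Fefferman-Stein inequality, that is, the boundedness of $M$ on $L^p(\ell^q)$ for $1<p<\infty$ and $1<q\le\infty$; see \cite{gly}.

\section{Cubes, arcs and couplings}\label{s2}

This section provides the tools for cutting two spaces into matching pieces of equal measure. We fix $\theta\in(0,1)$ until the end of Section \ref{s4}.

We need Christ's cubes \cite{ch} with boundary exponent $\theta$. Random cubes with boundary exponent close to $1$ were constructed by Hyt\"onen and Tapiola \cite{ht}. Since we need an estimate for every cube, we include a proof. For $S\subset\cx_0$, with $\cx_0$ as below, let
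$$\partial_tS\equiv\{x\in S:\ d(x,\cx_0\setminus S)<t\}.$$

\begin{lem}\label{l2.1}
Let $\cx$ be $n$-regular. There exist $\delta\in(0,1)$, a Borel set $\cx_0$ of full measure and Borel partitions $\mathcal D_k$, $k\in\zz$, of $\cx_0$, such that $\mathcal D_{k+1}$ refines $\mathcal D_k$ and each $Q\in\mathcal D_k$ satisfies

{\rm(i)} $\cx_0\cap B(z,\delta^k/8)\subset Q\subset B(z,3\delta^k)$ for some $z\in\cx$;

{\rm(ii)} $\mu(\partial_tQ)\le Ct^\theta\ell(Q)^{n-\theta}$ for all $t>0$.
\end{lem}

\begin{proof}
Let $\delta<1/100$. Until $\delta$ is chosen, all constants are independent of it. Let $Z_k$ be an enumerated maximal $\delta^k$-separated set. By Fubini's theorem, each $z\in Z_k$ has radii $r_z\in[\delta^k/4,\delta^k/2]$ and $R_z\in[\delta^k,2\delta^k]$ such that
\begin{equation}\label{2.1}
\mu(\{x:\ |d(x,z)-r|\le10\delta^{k+1}\})\ls\delta^{kn+1}\quad\text{for }r\in\{r_z,R_z\}.
\end{equation}
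The balls $B(z,r_z)$ are disjoint. The parent of $w\in Z_{k+1}$ is the point $z\in Z_k$ with $w\in B(z,r_z)$ if there is one, and otherwise the first $z\in Z_k$ with $w\in B(z,R_z)$.

A sequence $\{z_j\}_{j\in\zz}$ in which $z_j\in Z_j$ is the parent of $z_{j+1}$ converges, as $j\to\infty$, to a point $x$ with $d(x,z_j)<3\delta^j$ for all $j$. Let $K_{k,z}$ be the set of limits of such sequences with $z_k=z$. Since each $Z_j$ is locally finite, diagonal arguments show that $K_{k,z}$ is compact and that $\cx=\bigcup_{z\in Z_k}K_{k,z}$. If $z\in Z_k$ and $d(x,z)<\delta^k/8$, every such sequence with limit $x$ has $z_{k+1}\in B(z,r_z)$, and hence $z_k=z$.

Fix $z\in Z_k$. For $j\ge k$, call $w\in Z_j$ a boundary point if there are $w',w''\in Z_j$ within distance $8\delta^j$ of $w$, exactly one of which descends from $z$. There are at most $C$ boundary points in $Z_k$. Let $w\in Z_{j+1}$ be a boundary point, with parent $\widehat w$. Since $4\delta^j+8\delta^{j+1}\le8\delta^j$, the point $\widehat w$ is also a boundary point. Moreover, $w'$ and $w''$ have different parents, so one of the chosen balls of level $j$ contains exactly one of them. Thus $B(w,\delta^{j+1}/2)$ lies in a shell \eqref{2.1} of level $j$ whose center is within distance $5\delta^j$ of $\widehat w$. Comparing measures, we see that at most $C_1\delta^{1-n}$ boundary points have a given parent.

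If $x\in K_{k,z}$ is within distance $\delta^j$ of some $K_{k,z'}$ with $z'\ne z$, then $x$ is within distance $3\delta^j$ of a boundary point of $Z_j$. The set of these $x$ therefore has measure at most $C(C_1\delta)^{j-k}\delta^{kn}$. Choose $\delta$ so that $C_1\delta\le\delta^\theta$. Then the set $\cx_0$ of points which lie in only one $K_{k,z}$ for each $k$ has full measure, and the sets $Q\equiv\cx_0\cap K_{k,z}$ have the required properties.
\end{proof}

We call these sets \emph{cubes}. On $\rn$ we use instead the triadic cubes, which have the same properties with other constants.

Order the children of each cube. Laying the subcubes of a cube $Q$ along $[0,\mu(Q)]$ in this order, we assign to each of them an interval whose length is its measure. The intervals of the cubes containing $x\in Q$ shrink to a point $\tau_Q(x)$. The map $\tau_Q$ carries $\mu|_Q$ to Lebesgue measure, and changes by a constant when $Q$ is enlarged. We delete from $\cx_0$ the null set of points which some $\tau_Q$ maps to an endpoint of one of these intervals. Then each $\tau_Q$ is injective.

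An \emph{arc} is a set $I=\tau_Q^{-1}([a,b))$ with $0\le a<b\le\mu(Q)$. For $x\in I$, let
$$\rho_I(x)\equiv\min\{\tau_Q(x)-a,\ b-\tau_Q(x)\}.$$
Cubes are arcs, and a nonempty intersection of an arc with a cube is an arc. If two arcs, possibly in different spaces, have the same measure, the translation between their intervals defines a measure-preserving change of variables between them. We call it the \emph{order map}.

\begin{lem}\label{l2.2}
For every arc $I$, every $x\in\cx$ and all $r,t>0$,
$$\mu(B(x,r)\cap\partial_tI)\le Ct^\theta[\min\{r,\ell(I)\}]^{n-\theta}.$$
\end{lem}

\begin{proof}
Up to a null set, $I$ is the union of the maximal cubes $Q\subset I$, and there are at most $C$ of them in each generation. Since $Q\cap\partial_tI\subset\partial_tQ$ and $\theta<n$, Lemma \ref{l2.1}(ii) gives $\mu(\partial_tI)\ls t^\theta\ell(I)^{n-\theta}$. For the other bound, cover $\cx_0\cap B(x,r)$ by at most $C$ cubes $Q$ with $\ell(Q)\sim r$, and apply the first bound to the arcs $I\cap Q$.
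\end{proof}

For a nonempty compact set $G$, let $\cw(G)$ be the family of maximal cubes $W$ with $\diam W\le d(W,G)$. These \emph{Whitney cubes} partition $\cx_0\setminus G$, and $\ell(W)\sim d(x,G)$ for $x\in W$.

\begin{defn}\label{d2.1}
Let $\cx$ and $\cy$ be $n$-regular. Let $A\subset\cx$ and $A'\subset\cy$ be either arcs of the same measure or the whole spaces. A \emph{coupling} of $A$ and $A'$ is a Borel measure $\pi$ on $\cx\times\cy$ with marginals $\mu|_A$ and $\nu|_{A'}$. It is \emph{pinned} on a nonempty compact set $\Gamma\subset(A\times A')\cap\supp\pi$ if
\begin{equation}\label{2.2}
d(\xi,x)\sim d(\xi',y)\quad\text{for all }(\xi,\xi')\in\Gamma\text{ and }(x,y)\in\supp\pi.
\end{equation}
\end{defn}

\begin{lem}\label{l2.3}
Let $\pi$ be pinned on $\Gamma$. Then $\Gamma$ is the graph of a measure-preserving bi-Lipschitz bijection $\phi:G\to G'$ between compact sets. Up to null sets, $A\setminus G$ and $A'\setminus G'$ are disjoint unions of countably many arcs $I_\alpha$ and $I_\alpha'$, respectively, such that $\mu(I_\alpha)=\nu(I'_\alpha)$ and

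{\rm(i)} $I_\alpha\subset W$ and $I_\alpha'\subset W'$ for some $W\in\cw(G)$ and $W'\in\cw(G')$ with $\ell(W)\sim\ell(W')$, and each Whitney cube contains at most $C$ of the arcs;

{\rm(ii)} $d(\xi,x)\sim d(\phi(\xi),y)$ for all $\xi\in G$, $x\in I_\alpha$ and $y\in I_\alpha'$.

\noindent The constants depend on $\pi$ only through those in \eqref{2.2}.
\end{lem}

\begin{proof}
Let $G$ and $G'$ be the projections of $\Gamma$. By \eqref{2.2}, $\supp\pi$ meets each of $G\times\cy$ and $\cx\times G'$ exactly in $\Gamma$. This gives the first assertion, and also
$$\sum_{W'\in\cw(G')}\pi(W\times W')=\mu(W\cap A),\qquad
\sum_{W\in\cw(G)}\pi(W\times W')=\nu(W'\cap A').$$
Suppose that $\pi(W\times W')>0$. Then $W\times W'$ meets $\supp\pi$. For $\xi\in G$, the function $d(\xi,\cdot)$ varies by a factor of at most $2$ on $W$, and the same holds for $d(\phi(\xi),\cdot)$ on $W'$. Hence the estimate in (ii) holds on $W\times W'$, and so $\ell(W)\sim\ell(W')$. Taking $\xi$ nearest to $W$, we see that $W'$ lies within distance $C\ell(W)$ of $\phi(\xi)$. Thus each $W$ has at most $C$ such partners $W'$, and conversely. It remains to cut each of the arcs $W\cap A$ and $W'\cap A'$ into consecutive arcs whose measures are the positive numbers $\pi(W\times W')$.
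\end{proof}

We call the pairs $(I_\alpha,I'_\alpha)$ the \emph{links} of $\pi$.

\begin{lem}\label{l2.4}
For any $x_0\in\cx$ and $y_0\in\cy$, there exists a coupling of $\cx$ and $\cy$ pinned on $\{(x_0,y_0)\}$.
\end{lem}

\begin{proof}
Since $\mu$ has no atoms, there are increasing Borel sets $S_j$, $j\in\zz$, with $\mu(S_j)=2^j$, each lying between an open ball centered at $x_0$ and the closed ball of the same radius. On $S_{j+1}\setminus S_j$ we have $d(x_0,\cdot)\sim2^{j/n}$. Choose $S'_j\subset\cy$ in the same way, and take
$\pi\equiv\sum_j2^{-j}\mu|_{S_{j+1}\setminus S_j}\otimes\nu|_{S'_{j+1}\setminus S'_j}$.
\end{proof}

\section{Boundedness of composition operators}\label{s3}

Here we give two sufficient conditions for the boundedness of $f\mapsto f\circ\Phi$, and deduce Theorem \ref{t1.2}(i). Let $\Phi:\cx\to\cy$ be a measure-preserving change of variables between $n$-regular spaces, with domain $\cx_1$. The set
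$$E(r,t)\equiv\{x\in\cx_1:\ d(x,x')<tr\text{ and }d(\Phi(x),\Phi(x'))>r\text{ for some }x'\in\cx_1\}$$
is analytic, and hence measurable.

\begin{lem}\label{l3.1}
Let $t_0\in(0,1)$.

{\rm(i)} Suppose that, for all $y\in\cy$, $k\in\zz$ and $t\in(0,t_0]$,
\begin{equation}\label{3.1}
\mu\big(E(2^{-k},t)\cap\Phi^{-1}(B(y,2^{-k}))\big)\le Ct^\theta2^{-kn}.
\end{equation}
Then $f\mapsto f\circ\Phi$ is bounded on $\db$ if $sp<\theta$, and on $\df$ if $s\max\{p,q\}<\theta$.

{\rm(ii)} Suppose that, for the same $y$, $k$ and $t$,
\begin{equation}\label{3.2}
\sum_{i\ge k}\mu\big(E(2^{-i},t)\cap\Phi^{-1}(B(y,2^{-k}))\big)\le Ct^\theta2^{-kn}.
\end{equation}
Then it is bounded on both $\db$ and $\df$ if $sp<\theta$.
\end{lem}

\begin{proof}
Let $f$ belong to the space in question, and let $\|\cdot\|_*$ be the norm of $\ell^q(L^p)$ or $L^p(\ell^q)$, accordingly. Put
$$a_i(y)\equiv2^{is}\inf_{\lambda\in\mathbb C}m_{B(y,2^{2-i})}(|f-\lambda|),\qquad b_i\equiv2^{is}\Delta_{i-3}f.$$
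Then $\|\{b_i\}\|_*$ is comparable to the norm of $f$, and
\begin{equation}\label{3.3}
a_i(y)\ls b_i(z)\quad\text{whenever }d(y,z)<2^{-i}.
\end{equation}
Telescoping the means of $f$ over balls gives, for Lebesgue points $y$ and $y'$,
$$|f(y)-f(y')|\ls\sum_{i:\,2^{-i}<d(y,y')}2^{-is}[a_i(y)+a_i(y')].$$
Let $E_{i,m}\equiv\Phi(E(2^{-i},2^{-m}))$. If $d(x,x')<2^{-j}$ and $2^{-i}<d(\Phi(x),\Phi(x'))$, then both $\Phi(x)$ and $\Phi(x')$ lie in $E_{i,j-i}$. Consequently, almost everywhere,
$$2^{js}\Delta_j(f\circ\Phi)\ls Mh_j,\quad\text{where }
h_j\equiv\sum_{m\in\zz}2^{ms}(a_{j-m}\chi_{E_{j-m,m}})\circ\Phi.$$
Since $\Phi$ preserves the measure, the norm of $f\circ\Phi$ is at most
\begin{equation}\label{3.4}
C\sum_{m\in\zz}2^{ms}\|\{a_i\chi_{E_{i,m}}\}_i\|_*.
\end{equation}
By \eqref{3.3}, the terms with $2^{-m}>t_0$ contribute at most $C\|\{b_i\}\|_*$. Assume from now on that $2^{-m}\le t_0$.

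To prove (i), choose $u<\theta/s$ with $u>p$ in the Besov case and $u>\max\{p,q\}$ in the other case, and let $u'$ be the conjugate exponent. For $g\ge0$, Fubini's theorem, \eqref{3.3}, H\"older's inequality and \eqref{3.1} give
\begin{align*}
\int_{E_{i,m}}a_ig\,d\nu&\ls\int_\cy b_i(z)\,m_{B(z,2^{-i})}(g\chi_{E_{i,m}})\,d\nu(z)\\
&\ls2^{-m\theta/u}\int_\cy b_i[M(g^{u'})]^{1/u'}d\nu.
\end{align*}
By duality and the maximal inequalities, $\|\{a_i\chi_{E_{i,m}}\}_i\|_*\ls2^{-m\theta/u}\|\{b_i\}\|_*$. Summing in \eqref{3.4} gives (i).

As \eqref{3.2} implies \eqref{3.1}, in (ii) we need only treat $\df$ with $q>p$. Let $b\equiv\sup_ib_i\in L^p(\cy)$ and $\lambda>0$. If $a_i(y)>\lambda$, then $B(y,2^{-i})\subset\{b>c\lambda\}$ by \eqref{3.3}; in particular, these radii are bounded. Select from these balls, in order of decreasing radius, a maximal disjoint family $\{B(y_l,2^{-i_l})\}_l$. Whenever $a_i(y)>\lambda$, there is an $l$ with $i\ge i_l$ and $y\in B(y_l,2^{1-i_l})$. By \eqref{3.2},
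$$\sum_i\nu(E_{i,m}\cap\{a_i>\lambda\})\ls2^{-m\theta}\nu(\{b>c\lambda\}).$$
Integrating in $\lambda$ and using $q>p$, we obtain
$$\|\{a_i\chi_{E_{i,m}}\}_i\|_*^p\le\sum_i\int_{E_{i,m}}a_i^p\,d\nu\ls2^{-m\theta}\|b\|_{L^p}^p.$$
Since $sp<\theta$, we can again sum in \eqref{3.4}, and Lemma \ref{l3.1} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.2}(i)]
Let $(I_\alpha,I'_\alpha)$ be the links of the coupling in Lemma \ref{l2.4}, and let $\Phi$ be the order map on each link. By symmetry and Lemma \ref{l3.1}(i), it suffices to verify \eqref{3.1}.

Let $r\equiv2^{-k}$, and let $J\subset\cy$ be a cube with $\diam J\le r$ and $\ell(J)\sim r$. At most $C$ such cubes cover almost all of a ball of radius $r$. If $J$ meets $I'_\alpha$, let $J_\alpha\subset I_\alpha$ be the arc which corresponds to $J\cap I'_\alpha$. Then $E(r,t)\cap J_\alpha\subset\partial_{tr}J_\alpha$, and Lemma \ref{l2.2} gives
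$$\mu(E(r,t)\cap\Phi^{-1}(J))\ls(tr)^\theta\sum_\alpha\ell(J\cap I'_\alpha)^{n-\theta}.$$
If $J$ lies in a Whitney cube, the sum has at most $C$ nonzero terms. Otherwise, $J$ contains all the Whitney cubes which it meets, and $\cw(\{y_0\})$ has at most $C$ cubes in each generation. In both cases the sum is at most $Cr^{n-\theta}$, and \eqref{3.1} follows.
\end{proof}

\section{Parametrizations of uniformly rectifiable spaces}\label{s4}

In this section $\cx$ is uniformly rectifiable, and we construct a map $\Phi:\cx\to\rn$ which, together with its inverse, satisfies \eqref{3.2}. We first recall a theorem of Schul \cite[Corollary 1.2]{sc}.

\begin{lem}[\cite{sc}]\label{l4.1}
Every ball of radius $r$ in $\cx$ contains a compact set $F$ with $\mu(F)\ge cr^n$ which admits a $C$-bi-Lipschitz embedding into $\rn$.
\end{lem}

We also use two facts on monotone transport. A set $\Sigma\subset\rn\times\rn$ is \emph{cyclically monotone} if $\sum_iy_i\cdot(w_{i+1}-w_i)\le0$ for every finite cyclic sequence of points $(w_i,y_i)\in\Sigma$. This property is preserved by translating either factor and by exchanging the factors. First, any two compactly supported measures on $\rn$ with the same finite mass are the marginals of a measure with cyclically monotone support \cite{mc}. Second, a cyclically monotone set lies in the graph of the subdifferential of a proper convex function, which is a supremum of affine functions with slopes in the second projection of the set; see \cite[Theorem 24.8 and its proof]{ro}.

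The next lemma is a form of the well-known weak type estimate for second derivatives of convex functions.

\begin{lem}\label{l4.2}
Let $\Sigma\subset\rn\times\rn$ be cyclically monotone, with both projections of diameter at most $R$. For every $K>0$, there exists an open set $O\subset\rn$ with $|O|\le CR^n/K$ such that $|y-y'|\le K|w-w'|$ whenever $(w,y),(w',y')\in\Sigma$ and $w\notin O$.
\end{lem}

\begin{proof}
We may assume that both projections lie in $\overline{B(0,R)}$. The convex function $u$ given above is then $R$-Lipschitz on $\rn$. Let $\sigma$ be the restriction to $B(0,10R)$ of its distributional Laplacian. It is a positive measure, and integration by parts against a cutoff function shows that its mass is at most $CR^n$. Hence $O\equiv\{M\sigma>cK\}$ has measure at most $CR^n/K$.

Let $(w,y)\in\Sigma$ and $v(z)\equiv u(z)-u(w)-y\cdot(z-w)\ge0$. For $t\le8R$, the mean of $v$ on the sphere of center $w$ and radius $t$ equals
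$$c_n\int_0^t\tau^{1-n}\sigma(B(w,\tau))\,d\tau\ls t^2M\sigma(w).$$
Since $v$ is nonnegative and subharmonic, $v\ls r^2M\sigma(w)$ on $\overline{B(w,2r)}$ for $r\le2R$. Let $(w',y')\in\Sigma$ with $y'\ne y$ and $|w-w'|\le r\le2R$, and let $e\equiv(y'-y)/|y'-y|$. As $y'-y$ is a subgradient of $v$ at $w'$,
$$r|y'-y|\le v(w'+re)\ls r^2M\sigma(w).$$
Taking the infimum over these $r>0$ proves the lemma, provided that $c$ is small.
\end{proof}

The following lemma is the central step of the construction.

\begin{lem}\label{l4.3}
Let $A\subset\cx$ be a cube, and let $A'\subset\rn$ be an arc with $|A'|=\mu(A)$ and $\diam A'\ls\ell(A)$. Then some coupling $\pi$ of $A$ and $A'$ is pinned on a set $\Gamma$ with $\pi(\Gamma)\ge c\mu(A)$. The constants are independent of $A$ and $A'$.
\end{lem}

\begin{proof}
By Lemmas \ref{l2.1}(i) and \ref{l4.1} and inner regularity, there are a compact set $F\subset A$ with $\mu(F)\gs\mu(A)$ and a bi-Lipschitz embedding $\psi:F\to\rn$. The cubes $W\in\cw(F)$ which lie in $A$ partition $A\setminus F$. For each of them, let $x_W\in F$ be a point nearest to $W$. Define $h:A\to\rn$ by $h\equiv\psi$ on $F$ and $h\equiv\psi(x_W)$ on $W$. Let
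$$F_1\equiv F\setminus\bigcup_{W\subset A}B(x_W,\kappa\ell(W)).$$
The deleted set has measure at most $C\kappa^n\mu(A)$, so $\mu(F_1)\ge\mu(F)/2$ for a small fixed $\kappa>0$. For $\xi\in F_1$ and $x\in W$, both $d(\xi,x)$ and $d(\xi,x_W)$ are at least $c\ell(W)$, and they differ by at most $C\ell(W)$. Therefore
\begin{equation}\label{4.1}
|h(\xi)-h(x)|\sim d(\xi,x)\quad\text{for all }\xi\in F_1\text{ and }x\in A.
\end{equation}

Let $\gamma$ be a measure with cyclically monotone support whose marginals are the image of $\mu|_A$ under $h$ and Lebesgue measure on $A'$. Let $\{\gamma_w\}$ be its disintegration with respect to the first variable, and put
$$\pi\equiv\int_A\delta_x\otimes\gamma_{h(x)}\,d\mu(x).$$
This is a coupling of $A$ and $A'$, and $(h(x),y)\in\supp\gamma$ for $\pi$-almost all $(x,y)$. Apply Lemma \ref{l4.2} to $\supp\gamma$, and to the set obtained by exchanging the factors, to get sets $O_1$ and $O_2$. Let $\Gamma_0$ consist of those $(\xi,\xi')\in F_1\times A'$ for which $(h(\xi),\xi')\in\supp\gamma$, $h(\xi)\notin O_1$ and $\xi'\notin O_2$. Since $\psi^{-1}$ is Lipschitz,
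$$\pi(\Gamma_0)\ge\mu(F_1)-C|O_1|-|O_2|\gs\mu(A)$$
for a large fixed $K$. For $(\xi,\xi')\in\Gamma_0$, Lemma \ref{l4.2} and \eqref{4.1} give $|\xi'-y|\sim d(\xi,x)$ for $\pi$-almost all $(x,y)$, and hence on $\supp\pi$. We take for $\Gamma$ a compact subset of $\Gamma_0\cap\supp\pi$ with at least half of its measure.
\end{proof}

\begin{proof}[Proof that (i) implies (iii) in Theorem \ref{t1.1}]
Inside each cube of $\cw(\{0\})$ in $\rn$, we order the triadic cubes along a Peano curve (see \cite{mi}), so that consecutive cubes of one generation touch. Every arc $I'$ in such a Whitney cube then satisfies $\diam I'\ls\ell(I')$. All the arcs of $\rn$ constructed below are of this kind.

\smallskip
\emph{Step 1. A tree of cells.} A \emph{cell} $v$ is a pair $(A_v,A'_v)$ together with a pinned coupling. The root is $(\cx,\rn)$, with the coupling of Lemma \ref{l2.4} for $y_0=0$; we put $\ell_v\equiv\infty$ for the root. Every other cell consists of a cube and an arc of the same measure $\ell_v^n$, with the coupling of Lemma \ref{l4.3}. Lemma \ref{l2.3} attaches to each cell a map $\phi_v:G_v\to G_v'$ and a family of links.

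The children of $v$ are defined as follows. For each link $(I,I')$ of $v$, take the maximal cubes $Q\subset I$ with $\mu(Q)\le\inf_Q\rho_I$, and pair each $Q$ with the arc $Q'\subset I'$ which corresponds to it under the order map. These cubes cover almost all of $I$. By maximality, a child $a$ in this link satisfies
\begin{equation}\label{4.2}
\ell_a^n\le\rho_I\le C\ell_a^n\ \text{ on }A_a,\qquad
\ell_a^n\le\rho_{I'}\le C\ell_a^n\ \text{ on }A'_a.
\end{equation}
In particular, a link has at most $C$ children with $R/2<\ell_a\le R$. Summing over the children in one link, we thus have
\begin{equation}\label{4.3}
\sum_{a:\,\ell_a\le R}\ell_a^{n-\theta}\ls R^{n-\theta}\quad\text{for all }R>0.
\end{equation}
Every cell $v$ other than the root satisfies $\diam A'_v\ls\ell_v$ and
\begin{equation}\label{4.4}
|G'_v|\gs\ell_v^n,\qquad
|A'_v\cap B(y,R)|\gs R^n\quad\text{for }y\in A'_v\text{ and }R\le\ell_v.
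\end{equation}
For the last estimate, take a subarc of measure $cR^n$ which contains $y$. The same estimates hold for $A_v$ and $G_v$, with a subcube in place of the subarc.

The sets $G_v$ are pairwise disjoint, and so are the sets $G'_v$. The children of a cell $v$ other than the root have total measure at most $(1-c)\ell_v^n$. Hence the union $\cx_1$ of the sets $G_v$, over all cells except the root, has full measure, and so does the union of the sets $G'_v$. Setting $\Phi\equiv\phi_v$ on $G_v$, we obtain a measure-preserving change of variables. For $x\in\cx_1$, we have $x\in A_v$ if and only if $\Phi(x)\in A'_v$. Lemma \ref{l2.3} now shows that, for every cell $v$,
\begin{equation}\label{4.5}
d(\xi,x)\sim|\phi_v(\xi)-\Phi(x)|\quad\text{for }\xi\in G_v\text{ and }x\in A_v\cap\cx_1.
\end{equation}

It remains to prove \eqref{3.2}. We use only Lemmas \ref{l2.2} and \ref{l2.3} and the properties just listed. These are symmetric in $\cx$ and $\rn$, so the proof applies to $\Phi^{-1}$ as well.

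\smallskip
\emph{Step 2. The location of $E(r,t)$.} For a child $a$ of $v$, let $w_a\equiv\ell(W')$, where $W'\in\cw(G'_v)$ contains $A'_a$. We claim that, for suitable $t_0>0$ and $C_2\ge1$,
\begin{equation}\label{4.6}
E(r,t)\subset\bigcup_{a:\,r\le C_2w_a}\partial_{tr}A_a\quad\text{for }t\le t_0.
\end{equation}
Let $x$ and $x'$ be as in the definition of $E(r,t)$, and let $v$ be the last cell for which $A_v$ contains both. If $t_0$ is small, \eqref{4.5} shows that $x\notin G_v$. Thus $x\in A_a$ and $x'\notin A_a$ for a child $a$ of $v$, and so $x\in\partial_{tr}A_a$. Choose $\xi\in G_v$ with $d(\xi,x)\ls w_a$. By \eqref{4.5},
$$r<|\Phi(x)-\Phi(x')|\ls d(\xi,x)+d(\xi,x')\ls w_a+tr,$$
which gives \eqref{4.6}.

\smallskip
\emph{Step 3. Counting cells.} Fix a cube $J\subset\rn$ and let $R\equiv\ell(J)$. We say that $v$ meets $J$ if $A'_v\cap J\ne\emptyset$. By \eqref{4.4} and the disjointness of the sets $G'_v$,
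\begin{equation}\label{4.7}
\sum_{v\text{ meets }J,\ \ell_v\le\lambda R}\ell_v^n\ls(\lambda R)^n\quad\text{for }\lambda\ge1.
\end{equation}
Let $\cv$ be the set of cells $v$ with $\ell_v>R$ such that $J$ meets either $G'_v$ or a child $a$ of $v$ with $\ell_a\le R$. We claim that $\cv$ has at most $C$ elements.

Suppose that a child $b$ of $v$, in the link $(I,I')$, meets $J$ and has $\ell_b>C_3R$, where $C_3$ is large. Then $J$ lies in the Whitney cube which contains $I'$. The interval of $J$ has length $R^n$, so \eqref{4.2} shows that $J\subset I'$ and $\rho_{I'}\ge(C_3^n-1)R^n$ on $J$. By \eqref{4.2} again, $v\notin\cv$.

Thus no member of $\cv$ has a proper descendant $b$ which meets $J$ and has $\ell_b>C_3R$. The sets $A'_v$ with $v\in\cv$ and $\ell_v>C_3R$ are therefore disjoint, and by \eqref{4.4} there are at most $C$ of them. By \eqref{4.7}, there are also at most $C$ other members of $\cv$. This proves the claim.

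\smallskip
\emph{Step 4. Proof of \eqref{3.2}.} A ball of radius $2^{-k}$ is covered, up to a null set, by at most $C$ cubes $J$ with $2^{-k}\le\ell(J)\ls2^{-k}$. So it suffices to show that
\begin{equation}\label{4.8}
\sum_{r\le R}\mu(E(r,t)\cap\Phi^{-1}(J))\ls t^\theta R^n,
\end{equation}
where $r$ runs over the powers of $2$.

Let $E_1(r)$ be the union of the sets $\partial_{tr}A_a$ over the cells $a$ which meet $J$ and satisfy $\ell_a\le R$ and $r\le C_2w_a$. Group these cells by their parent $v$ and by the cube $W'\in\cw(G'_v)$ which contains $A'_a$. By Lemma \ref{l2.2}, Lemma \ref{l2.3}(i) and \eqref{4.3}, one group contributes to $\sum_{r\le R}\mu(E_1(r))$ at most
$$Ct^\theta[\min\{R,\ell(W')\}]^n=Ct^\theta|J\cap W'|.$$
For a fixed $v$, these cubes $W'$ are disjoint, and they lie in a ball of radius $C\ell_v$ unless $v$ is the root. So $v$ contributes at most $Ct^\theta[\min\{R,\ell_v\}]^n$. Each parent which occurs either belongs to $\cv$, or meets $J$ and has $\ell_v\le R$. By Step 3,
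$$\sum_{r\le R}\mu(E_1(r))\ls t^\theta R^n.$$

Now let $r\le R$, and let $x\in E(r,t)\cap\Phi^{-1}(J)$ lie outside $E_1(r)$. By \eqref{4.6}, $x\in\partial_{tr}A_a$ for some $a$ with $R<\ell_a<\infty$. Let $v$ be the last cell with $x\in A_v$ and $\ell_v>R$. Then $v\in\cv$, $v$ is not the root, and $x\in\partial_{tr}A_v$.

The cube $J$ lies in no cube of $\cw(G'_v)$. Otherwise $x$ would lie in a child $b$ of $v$ with $\ell_b\le R\le w_b$, and hence in $\partial_{tr}A_b\subset E_1(r)$. Therefore $d(J,G'_v)<\diam J$. By \eqref{4.5}, $A_v\cap\Phi^{-1}(J)$ then lies in one ball of radius $CR$. By Lemma \ref{l2.2} and Step 3, the set of all such $x$ has measure at most $C(tr)^\theta R^{n-\theta}$. Summing over $r\le R$ gives \eqref{4.8}. An application of Lemma \ref{l3.1}(ii) to $\Phi$ and $\Phi^{-1}$ finishes the proof.
\end{proof}

\section{Necessity of uniform rectifiability}\label{s5}

We now prove that (ii) implies (i) in Theorem \ref{t1.1}. Let $1/q\le s<1/p$, let $\Phi:\cx\to\rn$ preserve $\df$, and put $\Psi\equiv\Phi^{-1}$. We abbreviate $\|\cdot\|_{\df}$ to $\|\cdot\|$, and use it also for functions with values in a Hilbert space. In this section and the next, a cube is an arbitrary half-open Euclidean cube with sides parallel to the axes. We write $\lambda P$ for the cube concentric with $P$ of side $\lambda\ell(P)$. The subcubes of $P$ of \emph{depth} $m$ are those obtained by $m$ successive bisections of its sides.

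We begin with an estimate for test functions. Let $e_m\equiv\min\{2^{ms},2^{-m(1-s)}\}$, so that $\sum_{m\in\zz}e_m<\infty$.

\begin{lem}\label{l5.1}
On an $n$-regular space, let $f=\sum_kf_k$ be a finite sum of functions with values in a Hilbert space, where $|f_k|\ls2^{-ks}$ and $f_k$ is $C2^{k(1-s)}$-Lipschitz. Let $\Omega_k$ be the open $2^{-k}$-neighborhood of $\supp f_k$. Then $\|f\|\ls\|\{\chi_{\Omega_k}\}_k\|_{L^p(\ell^q)}$.
\end{lem}

\begin{proof}
The size condition for $j\le k$ and the Lipschitz condition for $j>k$ give $2^{js}\Delta_jf_k\ls e_{j-k}M\chi_{\Omega_k}$. Now use Young's inequality and the Fefferman-Stein inequality.
\end{proof}

For a ball $B=B(z,r)$, let $u_B\equiv\min\{1,(2-d(z,\cdot)/r)_+\}$. By Lemma \ref{l5.1}, $\|u_B\|\ls r^{n/p-s}$. Let $U_r:\cx\to\ell^2$ have the coordinates $u_{B(\zeta,r/4)}$, where $\zeta$ runs over a maximal $r/4$-separated set. Then
\begin{equation}\label{5.1}
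|U_r|\ls1\quad\text{and}\quad|U_r(z)-U_r(z')|\ls\min\{1,d(z,z')/r\}.
\end{equation}
If $d(z,z')\ge r$, some coordinate of $U_r$ equals $1$ at $z$ and $0$ at $z'$.

\begin{lem}\label{l5.2}
{\rm(i)} $|\Phi(S)|\sim\mu(S)$ for all Borel sets $S\subset\cx$.

{\rm(ii)} If $B\subset\cx$ is a ball of radius $r$ and $t\in(0,1)$, then $\Phi(B)$ is covered, except for a set of measure at most $Ct^{sp}r^n$, by at most $Ct^{-n}$ balls of radius $r$.

{\rm(iii)} There exists $\epsilon\in(0,1/2]$ such that, for all $z\in\cx$ and $j\in\zz$, some dyadic cube $P$ of side $2^{-j}$ satisfies $|P\cap\Phi(B(z,2^{-j}))|\ge\epsilon|P|$.
\end{lem}

\begin{proof}
Let $f$ be a function on an $n$-regular space and $g\equiv\sup_j2^{js}\Delta_jf$. Averaging the triangle inequality over a ball gives
\begin{equation}\label{5.2}
|f(x)-f(y)|\ls d(x,y)^s[g(x)+g(y)].
\end{equation}
Haj\l asz's Sobolev inequality \cite[Theorem 8.7]{ha}, for the metric $d^s$, therefore gives $\inf_\lambda\|f-\lambda\|_{L^{p^*}(B)}\ls\|f\|$ for all balls $B$, where $p^*\equiv np/(n-sp)$; see also \cite[Lemma 2.2]{gkz}. Apply this to $u_{B(z,r)}\circ\Psi$ on large balls of $\rn$. With $\sigma(S)\equiv|\Phi(S)|$, we obtain
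$$\min\{\sigma(B(z,r)),\ \sigma(\cx\setminus B(z,2r))\}\ls r^n.$$
If every neighborhood of some point $z$ had infinite $\sigma$-measure, it would follow that $\sigma(\cx\setminus\{z\})=0$, which is impossible. Closed balls of $\cx$ are compact, so $\sigma$ is finite on balls. Since $\sigma(\cx)=\infty$, we get $\sigma(B(z,r))\ls r^n$, and a covering argument gives $\sigma\ls\mu$. Exchanging the two spaces completes the proof of (i).

For (ii), let $f\equiv u_B\circ\Psi$ and $tr/4<2^{-j}\le tr/2$. By Chebyshev's inequality, $|\{\Delta_jf\ge1/2\}|\ls t^{sp}r^n$. At the other points $x$ of $\Phi(B)$, the mean of $f$ on $B(x,2^{-j})$ is at least $1/2$. Since $\int f\ls r^n$, a maximal disjoint family of these balls has at most $Ct^{-n}$ members, and their doubles cover all such $x$. This proves (ii). Part (iii) follows from (i) and (ii) with a small fixed $t$.
\end{proof}

\begin{proof}[Proof that (ii) implies (i) in Theorem \ref{t1.1} when $q=\infty$]
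Let $B\equiv B(z_0,2^{-k})$. For $k\le i\le k_1$, let $u_{i,\zeta}$ be the coordinates of $U_{2^{-i}}$ which do not vanish identically on $B$, and let
$$f\equiv\sum_{i=k}^{k_1}\sum_\zeta\pm2^{-is}u_{i,\zeta},$$
with independent random signs. By Lemma \ref{l5.1}, $\|f\circ\Psi\|\ls\|f\|\ls2^{-kn/p}$. If $z\in B$, $k\le i\le k_1$ and $d(z,z')\ge2^{-i}$, then $\mathbb E|f(z)-f(z')|\ge2^{-is}$. Put
$$D(x,y)\equiv[\min\{2^{-k},d(\Psi(x),\Psi(y))\}]^s,\qquad
g(x)\equiv\sup_j2^{js}m_{B(x,2^{-j})}(D(x,\cdot)).$$
Taking expectations and letting $k_1\to\infty$, we obtain $\|g\|_{L^p(\Phi(B))}\ls2^{-kn/p}$.

Let $P$ be given by Lemma \ref{l5.2}(iii) for $B$. Then $g\le C$ on a Borel set $S\subset P\cap\Phi(B)$ with $|S|\ge\epsilon|P|/2$. Since $D$ satisfies the triangle inequality, \eqref{5.2} holds with $D(x,y)$ on the left. Thus $\Psi$ is $C$-Lipschitz on $S$. Moreover, $\Psi(S)\subset B$ and $\mu(\Psi(S))\gs\mu(B)$ by Lemma \ref{l5.2}(i). Hence $\cx$ is uniformly rectifiable.
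\end{proof}

For the rest of the section, let $q<\infty$. Given $L\in\nn$ and $\eta\in(0,1)$, we call a cube $P$ \emph{good} if there is a point $z$ such that
$$|\{x\in P:\ d(\Psi(x),z)>3n2^L\ell(P)\}|\le\eta|P|,$$
and \emph{bad} otherwise. This definition and the next lemma apply to any measurable map $\Psi$ from $\rn$ to a separable metric space.

\begin{lem}\label{l5.3}
Let $P$ be bad and $1\le m\le L$, and define $j\in\zz$ by
$$2\sqrt n\,2^{-m}\ell(P)<2^{-j}\le4\sqrt n\,2^{-m}\ell(P).$$
There exists a union $T_m(P)$ of subcubes of depth $m$, with $|T_m(P)|\ge\frac\eta{2n}2^{-m}|P|$, which has the following property. If $|F(x)-F(y)|\ge\lambda$ whenever $x,y\in P$ and $d(\Psi(x),\Psi(y))\ge\ell(P)$, then $\Delta_jF\ge c\eta\lambda$ on $T_m(P)$. Here $c$ depends only on $n$.
\end{lem}

\begin{proof}
Call a subcube $R$ of depth $m$ \emph{torn} if, for every point $z$,
$$|\{y\in P\cap3R:\ d(\Psi(y),z)\ge\ell(P)\}|\ge\eta|R|/2.$$
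Let $T_m(P)$ be the union of the torn cubes. Taking $z=\Psi(x)$ gives the assertion about $F$. For a cube $R$ which is not torn, choose a point $z_R$ for which the inequality fails. If two such cubes $R$ and $R'$ are adjacent, then $d(z_R,z_{R'})<2\ell(P)$.

Join each ordered pair of subcubes of depth $m$ by the path of adjacent subcubes which adjusts the $n$ coordinates one after another. Each path has at most $n2^m$ steps, and each subcube lies on at most $n2^{m(n+1)}$ of the $2^{2mn}$ paths. Suppose that fewer than $\frac\eta{2n}2^{m(n-1)}$ cubes are torn. Then there is a cube $R$ such that the proportion of paths from $R$ which contain a torn cube is less than $\eta/2$. It follows that $d(\Psi(x),z_R)\le(2n2^m+1)\ell(P)$ on $P$, except on a set of measure at most $\eta|P|$. This is impossible, since $P$ is bad.
\end{proof}

The assumption $sq\ge1$ enters in the following Carleson estimate.

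\begin{lem}\label{l5.4}
For each $\eta\in(0,1)$, there exist $L\in\nn$ and $c,C>0$ such that, for every cube $P_0$ and every $\lambda>0$, the set of points which lie in more than $\lambda$ bad subcubes of $P_0$ has measure at most $Ce^{-c\lambda}|P_0|$.
\end{lem}

\begin{proof}
We first note that $\Phi$ also preserves the norm of $\ell^2$-valued functions $f=\{f_i\}$. Indeed, for finitely many $f_i$, random signs and $u\equiv\max\{p,q\}<\infty$, the inequalities of Minkowski and Khintchine give
$$\|f\|\ls\mathbb E\Big\|\sum_i\pm f_i\Big\|\le\Big(\mathbb E\Big\|\sum_i\pm f_i\Big\|^u\Big)^{1/u}\ls\|f\|.$$
The general case follows by monotone convergence.

Let $\beta(x)$ count the bad subcubes of $P_0$ which contain $x$ and whose depth is a multiple of $L$. We claim that, for suitable $L$ and $N$ independent of $P_0$,
\begin{equation}\label{5.3}
|\{\beta\ge N\}|\le|P_0|/2.
\end{equation}
Suppose that this fails. Keeping the first $N$ such cubes at each point, up to a large depth, we obtain a finite family $\cs$ with $\sum_{P\in\cs}\chi_P\le N$, and with equality on a set of measure greater than $|P_0|/2$. In the next estimates, the constants may depend on $\eta$, but not on $L$ or $N$.

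For $P\in\cs$, choose a $C/\ell(P)$-Lipschitz function $\varphi_P$ with $\chi_P\le\varphi_P\le\chi_{2P}$. Define functions on $\rn$ and on $\cx$, with values in Hilbert direct sums, by
$$V\equiv\{\ell(P)^s\varphi_P\}_{P\in\cs},\qquad
F\equiv\{\ell(P)^s(\varphi_P\circ\Phi)\,U_{\ell(P)}\}_{P\in\cs}.$$
Let $\cs_k$ consist of the cubes of $\cs$ with $2^{-k-1}<\ell(P)\le2^{-k}$, and let $\Omega_k$ be the $2^{-k}$-neighborhood of the union of their doubles. Then $\chi_{\Omega_k}\ls M(\sum_{P\in\cs_k}\chi_P)$. By Lemma \ref{l5.1} and the Fefferman-Stein inequality,
$$\|V\|\ls\|\{\chi_{\Omega_k}\}_k\|_{L^p(\ell^q)}\ls N^{1/q}|P_0|^{1/p}.$$
The product rule for differences and \eqref{5.1} give
$$2^{js}\Delta_jF\ls2^{js}\Delta_j(V\circ\Phi)+\sum_ke_{j-k}\,\chi_{\Omega_k}\circ\Phi.$$
Using Lemma \ref{l5.2}(i) and both directions of the norm equivalence, we conclude that
\begin{equation}\label{5.4}
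\|F\circ\Psi\|\ls\|F\|\ls N^{1/q}|P_0|^{1/p}.
\end{equation}

For the lower bound, put $Z_P\equiv\sum_{m=1}^L2^m\chi_{T_m(P)}$. Lemma \ref{l5.3} applies to $F\circ\Psi$ on $P$ with $\lambda=\ell(P)^s$. At a given point, different pairs $(P,m)$ give different values of $j$, because the depths of the cubes $P$ are multiples of $L$. Since $2^{msq}\ge2^m$, we obtain
\begin{equation}\label{5.5}
\sum_j[2^{js}\Delta_j(F\circ\Psi)]^q\gs\sum_{P\in\cs}Z_P.
\end{equation}
We have $0\le Z_P\le2^{L+1}$ and $m_P(Z_P)\ge\eta L/(2n)$, and $Z_P$ is constant on the subcubes of $P$ of depth $L$. Hence the functions $Y_P\equiv Z_P-m_P(Z_P)\chi_P$ are orthogonal, and
$$\Big\|\sum_{P\in\cs}Y_P\Big\|_{L^2}^2\le4^{L+1}N|P_0|.$$
If $N$ is large in terms of $L$ and $\eta$, Chebyshev's inequality shows that $\sum_PZ_P\ge\eta LN/(4n)$ on a set of measure at least $|P_0|/4$. By \eqref{5.5},
$$\|F\circ\Psi\|\gs(LN)^{1/q}|P_0|^{1/p}.$$
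This contradicts \eqref{5.4} if we choose first $L$ and then $N$ large. Thus \eqref{5.3} holds.

The set $\{\beta\ge N\}$ is a disjoint union of cubes whose depth is a multiple of $L$. Applying \eqref{5.3} in each of them and iterating, we get $|\{\beta\ge iN\}|\le2^{-i}|P_0|$ for $i\in\nn$. The other residue classes of the depth are handled by applying this to the subcubes of $P_0$ of depth less than $L$. Adding the $L$ estimates proves Lemma \ref{l5.4}.
\end{proof}

\begin{proof}[Proof that (ii) implies (i) in Theorem \ref{t1.1} when $q<\infty$]
Let $\epsilon$ be as in Lemma \ref{l5.2}(iii) and $\eta\equiv3^{-n}\epsilon/2$. Let $L$ be as in Lemma \ref{l5.4} and $K\equiv9n2^L$.

\smallskip
\emph{Step 1. Controlled cubes and critical scales.} Call a dyadic cube $P$ of $\rn$ \emph{controlled} if $3P$ is good. It then has a point $z_P\in\cx$ such that
\begin{equation}\label{5.6}
|\{x\in3P:\ d(\Psi(x),z_P)>K\ell(P)\}|\le\epsilon|P|/2.
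\end{equation}
Suppose that $P$ and $P'$ are controlled, and that either they have the same size and touch, or one is a child of the other. The two exceptional sets in \eqref{5.6} do not cover $3P\cap3P'$, and so
\begin{equation}\label{5.7}
d(z_P,z_{P'})\le K[\ell(P)+\ell(P')].
\end{equation}
We say that $P$ is \emph{near} $z\in\cx$ if it is controlled and $d(z,z_P)\le4K\ell(P)$. By \eqref{5.6} and Lemma \ref{l5.2}(i), at most $C$ cubes of side $2^{-j}$ are near points of a given set of diameter at most $2^{-j}$.

For $A\ge1$, call $j\in\zz$ \emph{$A$-critical} for $z$ if some uncontrolled dyadic cube $P$ of side $2^{-j}$ satisfies
$$|3P\cap\Phi(B(z,A2^{-j}))|\ge\epsilon|P|.$$
If $j$ is not $3K$-critical for $z$, then

(a) some cube of side $2^{-j}$ is near $z$;

(b) if a cube $P'$ of side $2^{-j-1}$ is near $z$, so is its parent $P$.

\noindent For (a), the cube of Lemma \ref{l5.2}(iii) must be controlled, and it is near $z$ by \eqref{5.6}. For (b), \eqref{5.6} shows that a subset of $3P'\subset3P$ of measure at least $|P|$ is mapped by $\Psi$ into $B(z,3K2^{-j})$. Hence $P$ is controlled, and \eqref{5.7} gives $d(z,z_P)\le(2K+3K/2)2^{-j}$.

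\smallskip
\emph{Step 2. There are few critical scales.} Let $N_k(z)$ be the number of $j\ge k$ which are $19K$-critical for $z$. We claim that
\begin{equation}\label{5.8}
\int_{B(z_0,2^{-k})}N_k\,d\mu\ls2^{-kn}.
\end{equation}
Let $\beta\equiv\sum\chi_{3P}$, where the sum is over the uncontrolled dyadic cubes of side at most $2^{-k}$. The triple of a dyadic cube is a subcube of depth one of the triple of some dyadic cube of twice the side, as one checks in each coordinate; compare \cite{ln}. So each cube $3P$ in this sum is obtained by bisections from the triple of a dyadic cube of side $2^{-k}$. By Lemma \ref{l5.4}, $\{\beta>\lambda\}$ has measure at most $Ce^{-c\lambda}2^{-kn}$ in every ball of radius $20K2^{-k}$.

Let $B^*\equiv B(z_0,20K2^{-k})$. By Lemma \ref{l5.2}(ii),
$$|\Phi(B^*)\cap\{\beta>\lambda\}|\ls(t^{sp}+t^{-n}e^{-c\lambda})2^{-kn}.$$
Choosing $t=e^{-c\lambda/(2n)}$ and integrating in $\lambda$, we get $\int_{\Phi(B^*)}\beta\ls2^{-kn}$. On the other hand, Fubini's theorem bounds the left side of \eqref{5.8} by
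$$\sum_P\frac1{\epsilon|P|}\int_{3P}\mu\big(B(z_0,2^{-k})\cap B(\Psi(x),19K\ell(P))\big)\,dx\ls\int_{\Phi(B^*)}\beta,$$
with $P$ as in the definition of $\beta$. This proves \eqref{5.8}.

\smallskip
\emph{Step 3. Lipschitz images.} For $E\subset\cx$, let $\Lambda(E)$ be the infimum of the Lipschitz constants of maps from subsets of $[0,1]^n$ onto $E$. By placing the domains in separated subcubes, we see that, if $E=E_1\cup\dots\cup E_m$, then
\begin{equation}\label{5.9}
\Lambda(E)\le C(m)\big[\max_i\Lambda(E_i)+\diam E\big].
\end{equation}
We claim that, for each integer $N\ge0$, there is a constant $L_N$ such that, for all $k\in\zz$,
\begin{equation}\label{5.10}
\Lambda(E)\le L_N2^{-k}\quad\text{if }\diam E\le2^{-k}\text{ and }N_k<N\text{ on }E.
\end{equation}
This implies that $\cx$ is uniformly rectifiable. Indeed, by \eqref{5.8}, there is a fixed $N$ such that $N_k<N$ on at least half of every ball of radius $2^{-k-1}$.

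We prove \eqref{5.10} by induction, the case $N=0$ being empty. Assume it for $N-1$. By \eqref{5.9}, it then also holds for $N-1$ and sets of diameter at most $32K2^{-k}$, with a larger constant. Constants below may depend on $N$.

Let $E$ be as in \eqref{5.10}. For $z\in E$, let $j(z)$ be the first $j\ge k$ which is $3K$-critical for $z$, or $\infty$ if there is none. On the set where $j(z)=k$, we have $N_{k+1}<N-1$, and the induction hypothesis applies. By \eqref{5.9}, we may discard this set.

To each remaining $z$ we attach a \emph{chain} of nested dyadic cubes near $z$, one of side $2^{-j}$ for each $j$ with $k\le j<j(z)$. If $j(z)<\infty$, take a cube from (a) at the scale $j(z)-1$, and its ancestors, which are near $z$ by (b). If $j(z)=\infty$, use in addition K\"onig's lemma. There are at most $C$ possible first cubes. By \eqref{5.9}, we may assume that all chains start with the same cube $P_0$.

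Let $\mathcal M$ be the family of maximal cubes among the last cubes of the finite chains. For $P\in\mathcal M$, let $E_P$ be the set of points whose chain contains $P$. Let $P$ be the last cube for $z$, and put $j\equiv j(z)$. Since $\diam E_P\le8K\ell(P)=16K2^{-j}$, the scale $j$ is $19K$-critical for every point of $E_P$. Thus $N_{j+1}<N-1$ on $E_P$. By the induction hypothesis, $E_P$ is the image of a subset of $\frac12P$ under a $C$-Lipschitz map $f_P$.

A point $z\in E$ which lies in no $E_P$ has an infinite chain containing no member of $\mathcal M$. The closures of its cubes shrink to a point $x(z)$, which is not interior to any $P\in\mathcal M$. Let $\Sigma\subset\overline{P_0}\times E$ consist of these pairs $(x(z),z)$ and of the graphs of the maps $f_P$. Its second projection is $E$. It remains to show that
$$d(z,z')\ls|x-x'|\quad\text{for }(x,z),(x',z')\in\Sigma.$$

We may assume that the two pairs do not lie on the graph of the same $f_P$. If one of them lies on the graph of $f_P$, the first coordinate of the other is not interior to $P$, and hence $\ell(P)\le4|x-x'|$. Let $j\ge k$ be an integer such that either $j=k$ or $2^{-j}\ge4|x-x'|$. The chains of $z$ and $z'$ then have cubes of side $2^{-j}$ whose closures contain $x$ and $x'$, respectively. These cubes coincide or touch, so \eqref{5.7} gives $d(z,z')\le10K2^{-j}$. Taking $j$ as large as possible, or letting $j\to\infty$ if $x=x'$, we obtain $d(z,z')\le80K|x-x'|$. This proves \eqref{5.10}, and with it Theorem \ref{t1.1}.
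\end{proof}

\section{Sharpness of the range of parameters}\label{s6}

We finally prove the two remaining statements of Section \ref{s1}.

\begin{proof}[Proof of Theorem \ref{t1.2}(ii)]
Let $\cx\equiv(\rn\times\{0\})\cup([0,1]^n\times\{1\})\subset\rr^{n+1}$, with the Euclidean distance and the $n$-dimensional Hausdorff measure. This space is uniformly rectifiable. The characteristic function of its second part is Lipschitz and has bounded support, so it belongs to $\df(\cx)$ by Lemma \ref{l5.1}. It therefore suffices to verify the familiar fact that $\chi_S\notin\df(\rn)$ when $sp\ge1$ and both $S$ and its complement have positive measure.

Choose a cube $P$ and $\eta>0$ with $\min\{|P\cap S|,|P\setminus S|\}>\eta|P|$. For each $m\in\nn$, the cube $P$ is bad, with $L=m$, for the real-valued map $7n2^m\ell(P)\chi_S$. By Lemma \ref{l5.3}, there is a set $T_m$ with $|T_m|\gs2^{-m}$ on which $\sup_j2^{js}\Delta_j\chi_S\gs2^{ms}$, with constants independent of $m$. Hence
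$$\|\chi_S\|_{\df}^p\gs\int_\rn\sup_m2^{msp}\chi_{T_m}\sim\sum_m2^{msp}|T_m|=\infty,$$
as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1.1}]
Let $\cx$ be $\rr^m$ with the metric $|x-y|^{m/n}$ and Lebesgue measure. It is $n$-regular, and $\df(\cx)=\dot F^{sm/n}_{p,q}(\rr^m)$ by Definition \ref{d1.2}. In view of Theorems \ref{t1.1} and \ref{t1.2}(i), we need only check that $\cx$ is not uniformly rectifiable.

Otherwise, Lemma \ref{l4.1} gives a bi-Lipschitz map into $\cx$ from a set $S\subset\rn$ of positive measure. Given $N\in\nn$, we can find, near a density point of $S$, a number $r>0$ and points $x_0,\dots,x_N\in S$ with $|x_N-x_0|\ge r/2$ and $|x_i-x_{i-1}|\le2r/N$. The triangle inequality in $\rr^m$ then gives $r^{n/m}\ls N(r/N)^{n/m}$, which is false for large $N$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ad} J. Azzam and D. D\k{a}browski, An $\alpha$-number characterization of $L^p$ spaces on uniformly rectifiable sets, arXiv:2009.10111.

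\bibitem{amv} J. Azzam, M. Mourgoglou and M. Villa, Quantitative differentiability on uniformly rectifiable sets, arXiv:2306.13017.

\bibitem{bhs} D. Bate, M. Hyde and R. Schul, Uniformly rectifiable metric spaces: Lipschitz images, bi-lateral weak geometric lemma and corona decompositions, arXiv:2306.12933.

\bibitem{bs} G. Bourdaud and W. Sickel, Changes of variable in Besov spaces, Math. Nachr. 198 (1999), 19--39.

\bibitem{bn} J. Bourgain and H.-M. Nguyen, A new characterization of Sobolev spaces, C. R. Math. Acad. Sci. Paris 343 (2006), 75--80.

\bibitem{bk} D. Burago and B. Kleiner, Separated nets in Euclidean space and Jacobians of biLipschitz maps, Geom. Funct. Anal. 8 (1998), 273--282.

\bibitem{ch} M. Christ, A $T(b)$ theorem with remarks on analytic capacity and the Cauchy integral, Colloq. Math. 60/61 (1990), 601--628.

\bibitem{ds91} G. David and S. Semmes, Singular Integrals and Rectifiable Sets in $\rn$, Ast\'erisque 193, 1991.

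\bibitem{ds93} G. David and S. Semmes, Analysis of and on Uniformly Rectifiable Sets, Amer. Math. Soc., Providence, 1993.

\bibitem{gkz} A. Gogatishvili, P. Koskela and Y. Zhou, Characterizations of Besov and Triebel-Lizorkin spaces on metric measure spaces, Forum Math. 25 (2013), 787--819; arXiv:1106.2561.

\bibitem{gly} L. Grafakos, L. Liu and D. Yang, Vector-valued singular integrals and maximal functions on spaces of homogeneous type, Math. Scand. 104 (2009), 296--310.

\bibitem{ha} P. Haj\l asz, Sobolev spaces on metric-measure spaces, Contemp. Math. 338 (2003), 173--218.

\bibitem{hmy} Y. Han, D. M\"uller and D. Yang, A theory of Besov and Triebel-Lizorkin spaces on metric measure spaces modeled on Carnot-Carath\'eodory spaces, Abstr. Appl. Anal. 2008, Art. ID 893409.

\bibitem{ht} T. Hyt\"onen and O. Tapiola, Almost Lipschitz-continuous wavelets in metric spaces via a new randomization of dyadic cubes, J. Approx. Theory 185 (2014), 12--30.

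\bibitem{j} P. W. Jones, Lipschitz and bi-Lipschitz functions, Rev. Mat. Iberoamericana 4 (1988), 115--121.

\bibitem{kyz} P. Koskela, D. Yang and Y. Zhou, Pointwise characterizations of Besov and Triebel-Lizorkin spaces and quasiconformal mappings, Adv. Math. 226 (2011), 3579--3621.

\bibitem{ln} A. K. Lerner and F. Nazarov, Intuitive dyadic calculus: the basics, Expo. Math. 37 (2019), 225--265.

\bibitem{mc} R. J. McCann, Existence and uniqueness of monotone measure-preserving maps, Duke Math. J. 80 (1995), 309--323.

\bibitem{mi} S. C. Milne, Peano curves and smoothness of functions, Adv. Math. 35 (1980), 129--157.

\bibitem{my} D. M\"uller and D. Yang, A difference characterization of Besov and Triebel-Lizorkin spaces on RD-spaces, Forum Math. 21 (2009), 259--298.

\bibitem{ro} R. T. Rockafellar, Convex Analysis, Princeton University Press, Princeton, 1970.

\bibitem{sc} R. Schul, Bi-Lipschitz decomposition of Lipschitz functions into a metric space, Rev. Mat. Iberoamericana 25 (2009), 521--531.

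\bibitem{su} A. Seeger and T. Ullrich, Haar projection numbers and failure of unconditional convergence in Sobolev spaces, Math. Z. 285 (2017), 91--119.

\bibitem{to} X. Tolsa, Mass transport and uniform rectifiability, Geom. Funct. Anal. 22 (2012), 478--527.

\bibitem{tr} H. Triebel, Bases in Function Spaces, Sampling, Discrepancy, Numerical Integration, European Mathematical Society, Z\"urich, 2010.

\bibitem{ve} S. K. Vodop'yanov and N. A. Evseev, Isomorphisms of Sobolev spaces on Carnot groups and quasi-isometric mappings, Siberian Math. J. 55 (2014), 817--848.

\bibitem{yz} D. Yang and Y. Zhou, New properties of Besov and Triebel-Lizorkin spaces on RD-spaces, Manuscripta Math. 134 (2011), 59--90.

\end{thebibliography}

\end{document}
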